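\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\RR}{\mathbb R}
\newcommand{\cV}{\mathcal V}
\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cC}{\mathcal C}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\sM}{\mathsf M}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{A Half Chi-Square Limit for the Likelihood Ratio\\ under Bivariate Interval Censoring}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We find the limit distribution of the nonparametric likelihood ratio statistic for the value of a distribution function on $\RR^2$ at a point, when the data are of current status type. The limit is $\frac12\chi^2_1$, free of the underlying distributions. The convergence holds outside a set of points whose area tends to zero. Inverting the test gives confidence intervals that need no tuning parameter and no estimate of a nuisance quantity.
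\end{abstract}

\section{Introduction and overview}

This paper is about inference for the joint distribution function $F_0$ of two event times, each of which is seen only through its status at an inspection time. Gao and Wellner \cite{GW} bounded the global error of the Maximum Likelihood Estimator (MLE) in this model by $n^{-1/3}$ times a power of $\log n$. They also noted that the distribution theory available on the line has no multivariate counterpart. On the line, the most useful part of that theory is the theorem of Banerjee and Wellner \cite{BW1}, which says that the likelihood ratio statistic for $F_0(t)$ has a universal limit law.

We prove a theorem of this kind in the plane. If the densities are continuous and positive, and the inspection times range over a rectangle inside the support of $F_0$, then
\[
2\log\lambda_n\ \to_d\ \tfrac12\chi_1^2 ,
\]
in measure as a function of the point $t$. The limit is neither the law $\chi_1^2$ of regular problems nor the law found on the line. It yields confidence intervals computed from the likelihood alone.

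Section~\ref{sec:line} recalls the univariate result. Section~\ref{sec:plane} describes the bivariate model and states Theorems~\ref{thm:main} and~\ref{thm:parabola}. The proofs are in Section~\ref{sec:proofs}, except for a proposition on an estimation problem in white noise, which is proved in the Appendix (Section~\ref{sec:app}). Section~\ref{sec:further} lists what remains open.

\section{Likelihood ratios for current status data on $\RR$}\label{sec:line}

Let $Y\sim F_0$ and $T\sim G_0$ be independent, and suppose that $n$ independent copies of $(T,\Delta)$ are observed, where $\Delta=1\{Y\le T\}$. The log-likelihood is
\[
l_n(F)=\sum_{i=1}^n\{\Delta_i\log F(T_i)+(1-\Delta_i)\log(1-F(T_i))\}.
\]
Its maximizer converges at a fixed point at rate $n^{-1/3}$, to a multiple of Chernoff's distribution \cite{GrW}. The multiple involves the unknown densities. This difficulty disappears if one uses
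\begin{equation}\label{eq:LR}
2\log\lambda_n(t,\theta)=2\Big\{\max_F l_n(F)-\max_{F:\,F(t)=\theta}l_n(F)\Big\}.
\end{equation}

\begin{thm}[Banerjee and Wellner, 2001]
Suppose that $F_0$ and $G_0$ are continuously differentiable near $t$, with positive derivatives at $t$. Then
\[
2\log\lambda_n(t,F_0(t))\to_d\int\{\mathbb S(x)^2-\mathbb S_0(x)^2\}\,dx .
\]
Here $\mathbb S$ is the slope of the greatest convex minorant of two-sided Brownian motion plus $x^2$, and $\mathbb S_0$ is its analogue under the constraint that the slope be nonpositive for $x<0$ and nonnegative for $x>0$.
\end{thm}

The resulting confidence intervals are studied in \cite{BW2,GJ}. The proof uses the description of both maximizers by convex minorants. No such description is known in the plane.

\section{Likelihood ratios for bivariate current status data}\label{sec:plane}

Now let $Y=(Y^1,Y^2)\sim F_0$ and $T=(T^1,T^2)\sim G_0$ be independent. The data are independent copies $X_i=(T_i,\Delta_i)$, $i\le n$, of $(T,\Delta)$, where $\Delta=(1\{Y^1\le T^1\},1\{Y^2\le T^2\})$. Under a distribution function $F$, the four values of $\Delta$ have the following probabilities given $T=u$:
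\begin{align*}
p_{11}(u;F)&=F(u),& p_{10}(u;F)&=F(u_1,\infty)-F(u),\\
p_{01}(u;F)&=F(\infty,u_2)-F(u),& p_{00}(u;F)&=1-F(u_1,\infty)-F(\infty,u_2)+F(u).
\end{align*}
The log-likelihood is $l_n(F)=\sum_i\log p_{\Delta_i}(T_i;F)$. We write $\hat F_n$ for any measurable choice of maximizer over all bivariate distribution functions, and define $\lambda_n(t,\theta)$ by \eqref{eq:LR}. Both maximizations are finite-dimensional concave programs, and $\lambda_n$ does not depend on the choice of $\hat F_n$.

Computation of the MLE is treated in \cite{Song,Maathuis}, and Song \cite{Song} gave a local minimax lower bound of order $n^{-1/3}$. Groeneboom \cite{Gr} proved asymptotic normality of a local average with a bandwidth, and left the local behavior of the MLE open. Global rates in related models appear in \cite{FGS,KKG}. The closest results on pointwise inference that we know concern other estimators and other constraints: block estimators in coordinatewise isotonic regression \cite{DHZ}, and spline versions of the highly adaptive lasso \cite{vdL}. We know of no earlier limit theorem for \eqref{eq:LR} in the bivariate model.

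We assume the following.
\begin{itemize}
\item[(A1)] $G_0$ is concentrated on a compact rectangle $S\subset(0,\infty)^2$, on which it has a continuous, strictly positive density $g_0$.
\item[(A2)] $F_0$ has bounded marginal densities, and a density $f_0$ that is continuous and strictly positive on a neighborhood of $S$.
\end{itemize}
Thus $p_\delta:=p_\delta(\cdot\,;F_0)$ is continuous and bounded away from zero on $S$ for each $\delta$. This differs from \cite{GW}, where the inspection times fill the whole support of $F_0$. Let $d_K$ denote the Kolmogorov distance between the laws of two random variables.

\begin{thm}\label{thm:main}
Under {\rm(A1)} and {\rm(A2)},
\[
\int_S d_K\Big(2\log\lambda_n(t,F_0(t)),\ \tfrac12\chi_1^2\Big)\,dt\to0 .
\]
\end{thm}

Equivalently, the convergence is uniform in $t$ outside deterministic sets whose area tends to zero. We do not prove it at a prescribed point. The theorem follows from a description of the whole profile likelihood.

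\begin{thm}\label{thm:parabola}
Assume {\rm(A1)} and {\rm(A2)}. There are deterministic $s_n(t)\asymp n^{-1/3}(\log n)^{1/2}$, uniformly in $t\in S$, such that $Z_n(t)=(\hat F_n(t)-F_0(t))/s_n(t)$ satisfies, for all $x_0,\varepsilon>0$,
\begin{equation}\label{eq:parab}
\int_S P\Big\{\sup_{|x|\le x_0}\Big|2\log\lambda_n\big(t,F_0(t)+xs_n(t)\big)-\tfrac12(Z_n(t)-x)^2\Big|>\varepsilon\Big\}\,dt\to0,
\end{equation}
and
\begin{equation}\label{eq:normal}
\int_S d_K\big(Z_n(t),N(0,1)\big)\,dt\to0 .
\end{equation}
\end{thm}

The function $\theta\mapsto\log\lambda_n(t,\theta)$ is convex, so the following is immediate.

\begin{cor}
Let $z$ be the upper $\alpha/2$ quantile of $N(0,1)$, and let $C_n(t)=\{\theta:2\log\lambda_n(t,\theta)\le z^2/2\}$. Under {\rm(A1)} and {\rm(A2)}, $C_n(t)$ is an interval and
\[
\int_S\big|P\{F_0(t)\in C_n(t)\}-(1-\alpha)\big|\,dt\to0 .
\]
For $t$ uniform on $S$, its endpoints are $\hat F_n(t)\pm(z+o_p(1))s_n(t)$.
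\end{cor}

At level $95\%$ the critical value is $1.92$.

Here is the plan of the proof. We add a multiple of $F(t)$ to the log-likelihood and show that the maximizer responds linearly. The reason is that about $\log n$ shapes of rectangles around $t$, all of area about $n^{-1/3}$, contribute equally. In a regular problem the coefficient of the response equals the variance of the estimator. Here a scaling law makes it twice the variance, which explains the factor $\frac12$. The main obstacle is that $F\mapsto F(t)$ is not continuous in $L_2$, so that very small rectangles might contribute too. Lemmas~\ref{lem:chaos} and~\ref{lem:fine} rule this out.

Several ideas are borrowed. Lemma~\ref{lem:width} is the thresholding argument of wavelet shrinkage \cite{DJ}. The Riesz product in the Appendix goes back to Hal\'asz \cite{Hal} and Temlyakov \cite{Tem}; see \cite{BGL} for the related entropy bounds for distribution functions. Averaging likelihood ratios over the position of a signal is standard in minimax testing \cite{IS}, and Bilyk, Neumayer and Ullrich \cite{BNU} use a similar second moment calculation for Gaussian sums over dyadic rectangles. The comparison of risk with degrees of freedom in monotone regression is due to Meyer and Woodroofe \cite{MW}.

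\section{Proofs}\label{sec:proofs}

Fix an integer $L\ge3$. After increasing affine changes of the axes we may take $S=[0,L]^2$. We prove Theorem~\ref{thm:parabola} with the integrals taken over $S^\circ=(1,L-1]^2$. This suffices, since $L$ is arbitrary and the $s_n$ defined in \eqref{eq:sn} does not depend on $L$. Put
\[
k=\lceil\tfrac13\log_2n\rceil,\qquad N=k2^k,\qquad \sigma=(N/n)^{1/2}\asymp k^{1/2}2^{-k}.
\]
Throughout, $n$ is large, and $c,C$ are positive constants that may depend on $L,F_0,G_0$. We write $\ip\cdot\cdot$ and $\|\cdot\|$ for the inner product and norm of $L_2(S)$, and $\|\cdot\|_p$ for the $L_p$ norm of a random variable. The symbol $o_1(N)$ denotes a random variable with $E|\cdot|=o(N)$.

\subsection{Haar expansions}

For $i\ge0$, let $I_i(x)$ be the left-open dyadic interval of length $2^{-i}$ containing $x$, and let $P_i$ average over these intervals. Put $I_{-1}(x)=(-\infty,\lceil x\rceil]$ and $P_{-1}=0$. The range of $P_i-P_{i-1}$ on $[0,L]$ has an orthonormal basis consisting of indicators of unit intervals if $i=0$, and of Haar functions if $i\ge1$.

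The tensor products $h$ of these functions form an orthonormal basis of $L_2(S)$. Each has a \emph{shape} $s=(s_1,s_2)$, given by its two indices $i$, and a \emph{level} $|h|=|s|=s_1+s_2$. The functions of shape $s$ are translates of one another, their number is of order $2^{|s|}$, and their supports partition $S$. We write $W_h=\ip Wh$. The projection $\Pi_m$ on the levels up to $m$ is given by
\[
\Pi_mW(t)=\ip W{K_t^m},\qquad K^m_t=\sum_{|h|\le m}h(t)h .
\]

Let $\cV$ be the space of functions $W(u)=\nu((-\infty,u])$, $u\in S$, where $\nu$ is a finite signed measure on $\RR^2$. Let $\|W\|_\cV$ be the infimum of the total variation of such $\nu$. For $0\le i\le m+1$ put $B_i(t)=I_{i-1}(t_1)\times I_{m-i}(t_2)$.

For a dyadic interval $I$, let $\phi_I$ equal $1$ on $I$ and decrease linearly to $0$ across the two neighboring intervals of the same length. For $I=(-\infty,r]$, let it decrease across $[r,r+1]$. For a product $B$ of intervals, $\phi_B$ is the tensor product. Define
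\[
\beta^m_t=\sum_{i=0}^{m+1}\partial_{12}\phi_{B_i(t)},\qquad
\cK_t^m(u)=\sum_{|s|\le m}2^{|s|}1\{|u_1-t_1|\le2^{1-s_1},\ |u_2-t_2|\le2^{1-s_2}\},
\]
where $\partial_{12}$ is the mixed derivative. For $t\in S^\circ$ the function $\beta_t^m$ is supported in $S$, and $|K_t^m|+|\beta_t^m|\le C\cK_t^m$.

\begin{lem}\label{lem:haar}
Let $m\ge1$, and let $W\in\cV$ be represented by $\nu$.
\begin{itemize}
\item[(a)] $\sum_{h\text{ of shape }s}|W_h|\le C2^{-|s|/2}\|W\|_\cV$.
\item[(b)] $|W(t)-\Pi_mW(t)|\le\sum_{i=0}^{m+1}|\nu|(B_i(t))$. If $2^m\le n$, then with probability at least $1-n^{-10}$, simultaneously for all $W$,
\[
\sum_{i=1}^n|W-\Pi_mW|(T_i)+n\int|W-\Pi_mW|\,dG_0\le Cm(n2^{-m}+\log n)\|W\|_\cV .
\]
\item[(c)] If $D=F-F_0$ for a distribution function $F$, and $t\in S^\circ$, then
\[
|D(t)-\Pi_mD(t)|\le\ip D{\beta_t^m}+Cm2^{-m}.
\]
\item[(d)] $\displaystyle\ip{\cK_t^m}{\cK_{t'}^m}\le C2^m\min\Big\{m,\ 1+\log_+\frac{2^{-m}}{|t_1-t_1'||t_2-t_2'|}\Big\}$.
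\end{itemize}
\end{lem}

\begin{proof}
For (a) and the first part of (b) it is enough to consider a point mass at $y$. The step function $x\mapsto1\{y_1\le x\}$ has at most $L$ nonzero coefficients at level $i$, each $O(2^{-i/2})$. This gives (a). Its images under $P_i-P_{i-1}$ and $1-P_i$ are bounded at $x$ by $1\{y_1\in I_{i-1}(x)\}$ and $1\{y_1\in I_i(x)\}$ respectively. Now use
\begin{equation}\label{eq:decomp}
1-\Pi_m=\sum_{i=0}^m(P_i-P_{i-1})\otimes(1-P_{m-i})+(1-P_m)\otimes1 .
\end{equation}
As $y$ and $i$ vary, $\{t\in S:y\in B_i(t)\}$ runs through $O(m2^m)$ rectangles of area $O(2^{-m})$. Bernstein's inequality for the number of inspection times in each of them completes (b).

For (c), take $\nu=F-F_0$, viewed as a measure, so that $|\nu|\le\nu+2F_0$. We have $1_B\le\phi_B$, $\int\phi_B\,d\nu=\ip D{\partial_{12}\phi_B}$, and $\int\phi_{B_i(t)}\,dF_0\le C2^{-m}$.

For (d), consider shapes $s,s'$ with coordinatewise minimum $p$, and put $u=m-|p|$. They contribute at most $C2^{m-u}$, and nothing unless $|t_j-t_j'|\le2^{2-p_j}$ for $j=1,2$. Each $p$ arises from at most $(2u+1)^2$ pairs. For given $u$, the number of contributing $p$ is at most $m+1$, and at most $u+C$ plus a multiple of the $\log_+$ term in (d). Sum over $u$.
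\end{proof}

Call a random function $W$ \emph{admissible} if $\|W\|_\cV\le C\sqrt n$ surely and $E\|W\|^2\le CN$.

\begin{lem}\label{lem:width}
Let $\|\zeta_h\|_8\le C$ for all $h$. Let $W$ be random, arbitrarily dependent on the $\zeta_h$, with $\|W\|_\cV\le C\sqrt n$ and $E\|W\|^2=r^2N$. Then for $j,J\ge0$,
\begin{align}
E\sum_{|h|=k+j}|\zeta_hW_h|&\le C(1+r)N2^{-j/5},\label{eq:level}\\
E\sum_h|\zeta_hW_h|&\le CN\{rw_J+(1+r)2^{-J/5}\},\qquad w_J^2=\frac1N\sum_{|h|\le k+J}E\zeta_h^2 .\label{eq:width}
\end{align}
In particular, the sum is $o_1(N)$ if $W$ is admissible and $w_J\to0$ for each fixed $J$.
\end{lem}

\begin{proof}
By Lemma~\ref{lem:haar}(a), the terms of \eqref{eq:level} with $|\zeta_h|\le2^{j/4}$ add up to at most $C(k+j)2^k2^{-j/4}$. By the Cauchy--Schwarz inequality, the others contribute at most
\[
r\sqrt N\,\{C(k+j)2^{k+j}2^{-3j/2}\}^{1/2}.
\]
This proves \eqref{eq:level}. For \eqref{eq:width}, apply Cauchy--Schwarz to the levels up to $k+J$.
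\end{proof}

We apply the lemma to two kinds of noise. The first is an \emph{empirical functional}
\[
\zeta(W)=n^{-1/2}\sum_i\{\omega(X_i)W(T_i)-E\omega(X_1)W(T_1)\},
\]
with $\omega$ bounded. Rosenthal's inequality gives $\|\zeta(h)\|_p\le C_p\sup|\omega|$ when $2^{|h|}\le n$. The higher levels are handled together by Lemma~\ref{lem:haar}(b). So \eqref{eq:width} bounds $E|\zeta(W)|$, up to an additional term $O(\log^2n)$.

The second is Gaussian white noise $\xi$. For a bounded operator $\mathsf T$ on $L_2(S)$, put $\xi(\mathsf TW)=\sum_h\xi(\mathsf Th)W_h$. By Lemma~\ref{lem:haar}(a), this series almost surely converges uniformly on balls of $\cV$. It equals $\int\xi(\mathsf T1_{[y,\infty)})\,\nu(dy)$, with the continuous version of the integrand, and so does not depend on the basis. We also write it as $\ip\xi{\mathsf TW}$. If $\mathsf T$ is multiplication by a bounded $\omega$, then $w_J\le C2^J\|\omega\|$. Optimizing over $J$ gives
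\begin{equation}\label{eq:smallweight}
E|\xi(\omega W)|\le C\|\omega\|^{1/6}N\qquad\text{for admissible }W .
\end{equation}

Let $\sM$ be convolution, on the torus $(\RR/L\mathbb Z)^2$, with $\ell^{-2}\varphi(\cdot/\ell)$. Here $\varphi$ is a smooth even probability density on $[-1,1]^2$ and $\ell=k^22^{-k}$. For fixed $J$, all but $o(N)$ of the $h$ with $|h|\le k+J$ satisfy $\min(s_1,s_2)\ge4\log_2k$. Hence, for continuous $\omega$ and points $u_h$ in the support of $h$,
\begin{equation}\label{eq:regular}
\sum_{|h|\le k+J}\big\{\|(\omega-\omega(u_h))h\|^2+\|(\sM-1)h\|^2\big\}=o(N).
\end{equation}

\begin{lem}\label{lem:gram}
Let $\omega$ be bounded. With probability at least $1-Cn^{-10}$, for all $W,W'$ in a fixed ball of $\cV$,
\[
\Big|\frac1n\sum_i\omega(X_i)(WW')(T_i)-E\,\omega(X_1)(WW')(T_1)\Big|\le n^{-1/25}(\|W\|^2+\|W'\|^2)+n^{-4/5}.
\]
\end{lem}

\begin{proof}
Take $2^m\asymp n^{0.85}$. Since $\sum_{|h|\le m}h^2\le Cm2^m$, the matrix Bernstein inequality \cite{Tropp} bounds the deviation of this bilinear form on the range of $\Pi_m$ by $n^{-0.075+o(1)}$ in operator norm. The same holds with $\omega=1$. By Lemma~\ref{lem:haar}(b), $W-\Pi_mW$ is $O(m)$ uniformly, and its empirical and population second moments are $O(m^22^{-m})$. The cross terms are therefore at most $(\|W\|+\|W'\|)n^{-0.425+o(1)}$, and the claim follows.
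\end{proof}

\subsection{A periodic problem in white noise}

Regard $S$ as a torus with Lebesgue measure $\lambda$. Let $\mathcal M$ be the set of nonnegative measures on it with the same marginals as $\lambda$. Let $b$ be the periodic sawtooth with mean zero and derivative $\delta_0-1/L$, and put
\[
A\mu(t)=\int b(t_1-y_1)b(t_2-y_2)\,\mu(dy),\qquad \cC_a=\{aA\mu:\mu\in\mathcal M\}.
\]
Then $\partial_{12}A\mu=\mu-\lambda$ for $\mu\in\mathcal M$. Define
\[
U=U_a(\xi)=\mathop{\rm argmax}_{W\in\cC_a}\{\xi(W)-\tfrac12\|W\|^2\},
\]
and set
\[
v(a)=EU(0)^2,\qquad \rho(a)=L^{-2}E\xi(U),\qquad \rho_J(a)=L^{-2}E\xi(\Pi_{k+J}U).
\]

\begin{prop}\label{prop:wn}
Let $a/\sqrt n$ stay in a compact subset of $(0,\infty)$.
\begin{itemize}
\item[(a)] The pair $(\xi,U)$ is stationary, $EU=0$ and $\|U\|_\cV\le Ca$. For $f\in L_2(S)$ we have $\|U_a(\xi+f)-U_a(\xi)\|\le\|f\|$, and for deterministic $f$ the variable $\ip Uf$ is sub-Gaussian with variance parameter $\|f\|^2$.
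\item[(b)] $v(a)\asymp N$, and $E\|U-\Pi_{k+J}U\|^2+|\rho(a)-\rho_J(a)|\le C2^{-J/5}N$. With probability at least $1-n^{-10}$, $\sup|U|\le Ck2^{k/2}$.
\item[(c)] Let $\omega$ be continuous and periodic, $W$ admissible, and $Z=\xi$ or $Z=U$. Then $\ip Z{\omega(\sM-1)W}$, $\ip Z{(\sM-1)(\omega W)}$ and $\|(\sM-1)U\|^2$ are $o_1(N)$. Also $E\xi(\omega U)=\rho(a)\int\omega$.
\item[(d)] Let $\chi\in C_c^\infty((0,L)^2)$ with $0\le\chi\le1$. If $W$ is admissible and $\partial_{12}W\ge-a$ near the support of $\chi$, then $\ip{\xi-U}{\chi(W-U)}\le o_1(N)$.
\item[(e)] $v$ is regularly varying at infinity with index $2/3$, and $\rho(a)=(2+o(1))v(a)$.
\item[(f)] $U(0)/\sqrt{v(a)}\to_dN(0,1)$.
\item[(g)] Let $t$ be uniform on $S$ and independent of $\xi$, let $\tau=\tau(t)$ be bounded, and fix $J\le J'$. Then
\[
\big\langle U_a(\xi+\tau K_t^{k+J}/\sqrt N)-U_a(\xi),\,K_t^{k+J'}\big\rangle=\tau\rho_J(a)/\sqrt N+o_p(\sqrt N).
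\]
\end{itemize}
\end{prop}

With $\cI=g_0\sum_\delta1/p_\delta$, we can now define
\begin{equation}\label{eq:sn}
a(t)=\{n\cI(t)\}^{1/2}f_0(t),\qquad s_n(t)^2=\frac{v(a(t))}{n\cI(t)} .
\end{equation}
By (b), $s_n(t)\asymp\sigma$. By the scaling identity \eqref{eq:scale} in the Appendix, $s_n$ is unaffected by the choice of $L$.

\subsection{Approximation of the MLE}

For a distribution function $F$ write
\[
l(F)=l_n(F)-l_n(F_0),\qquad D=F-F_0,\qquad D_\delta=p_\delta(\cdot\,;F)-p_\delta,\qquad \|D\|_*^2=\sum_\delta\|D_\delta\|^2 .
\]
A hat refers to $\hat F=\hat F_n$. Let $e_\delta=1$ for $\delta=11,00$ and $e_\delta=-1$ otherwise. Then $\|D_\delta\|_\cV\le8$, $\sum_\delta D_\delta=0$, and $D_\delta-e_\delta D$ is \emph{additive}, that is, a sum of two functions of one variable. The score
\[
\mathbb G(F)=\sum_i\frac{D_{\Delta_i}(T_i)}{p_{\Delta_i}(T_i)}=\sum_\delta\sum_i\Big(\frac{1\{\Delta_i=\delta\}}{p_\delta(T_i)}-1\Big)D_\delta(T_i)
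\]
is a sum of four empirical functionals evaluated at $\sqrt nD_\delta$.

\begin{lem}\label{lem:rate}
$E\|\hat D\|_*^2\le C\sigma^2$. Thus each $\sqrt n\hat D_\delta$ is admissible.
\end{lem}

\begin{proof}
We have $\log(1+x)\le x-cx^2$ for $-1\le x\le C$. Since $l(\hat F)\ge0$, this gives $c\sum_i\hat D_{\Delta_i}(T_i)^2\le\mathbb G(\hat F)$. Put $r^2=E\|\hat D\|_*^2/\sigma^2$. Lemmas~\ref{lem:width} and~\ref{lem:gram} yield $cr^2N\le C(1+r)N$.
\end{proof}

The functional
\[
\xi_n(f)=n^{-1/2}\sum_i\frac{e_{\Delta_i}f(T_i)}{p_{\Delta_i}(T_i)\,\cI(T_i)^{1/2}}
\]
has mean zero and variance $\|f\|^2$. Zhai \cite[Theorem 1.1]{Zhai} proved that the normalized sum of $n$ i.i.d.\ centered vectors in $\RR^q$, each of norm at most $\beta$, is within quadratic Wasserstein distance $5\sqrt q\,\beta(1+\log n)/\sqrt n$ of the Gaussian law with the same covariance. Take $m_0=k+\lceil\sqrt k\rceil$ and apply this to $(\xi_n(h))_{|h|\le m_0}$, for which $q$ and $\beta^2$ are $n^{1/3+o(1)}$. We obtain a white noise $\xi$, with $(1-\Pi_{m_0})\xi$ independent of the sample, such that
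\begin{equation}\label{eq:couple}
\xi^*:=\Pi_{m_0}\xi_n+(1-\Pi_{m_0})\xi\qquad\text{satisfies}\qquad E\|\xi^*-\xi\|^2\to0 .
\end{equation}

Divide $S$ into dyadic squares $Q$ of side $2^{-M}$. Let $\cI_Q$ be the value of $\cI$ at the center of $Q$, and put
\[
a_Q=(n\cI_Q)^{1/2}\max_Qf_0,\qquad U_Q=U_{a_Q}(\xi).
\]

\begin{lem}\label{lem:approx}
There are numbers $\varepsilon_M\to0$ such that, for $\Pi$ equal to the identity or to $\Pi_{k+J}$ with $J$ fixed,
\begin{equation}\label{eq:approx}
\limsup_n\frac1N\sum_QE\int_Q\big(\sqrt n\,\Pi\hat D-\cI_Q^{-1/2}\Pi U_Q\big)^2\le\varepsilon_M .
\end{equation}
Consequently $\lim_{J\to\infty}\limsup_n\sigma^{-2}E\|\hat D-\Pi_{k+J}\hat D\|^2=0$.
\end{lem}

\begin{proof}
Fix $\eta\in(0,1)$. Take $M$ so large that $f_0$ and $\cI$ oscillate on each $Q$ by at most $\eta/2$ times their minima. Choose smooth $\chi_Q$ with values in $[0,1]$, supported in the interior of $Q$ and equal to $1$ except on a fraction $\eta$ of $Q$. Put
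\[
V=\sqrt n\hat D,\qquad \bar V=\sum_Q1_Q\cI_Q^{-1/2}U_Q,\qquad V^*=(1-\eta)\sum_Q\chi_Q\cI_Q^{-1/2}\sM U_Q .
\]
Below, $C$ does not depend on $\eta$ or $M$, while the $o(N)$ terms may. Stationarity and Proposition~\ref{prop:wn}(c) give
\begin{equation}\label{eq:VV}
E\|V^*-\bar V\|^2\le C\eta N+o(N).
\end{equation}

\emph{A competitor.} On the event in Proposition~\ref{prop:wn}(b), $\sup|\nabla\sM U_Q|\le Ck2^{k/2}/\ell=o(\sqrt n)$. Also $\partial_{12}\sM U_Q\ge-a_Q$. By the product rule, $\partial_{12}V^*\ge-\sqrt nf_0$. So $F^*=F_0+V^*/\sqrt n$ is a distribution function with the same marginals as $F_0$, and $\sup|F^*-F_0|\to0$.

Let $x_i=p_{\Delta_i}(T_i;\hat F)/p_{\Delta_i}(T_i;F^*)-1$. Since $l(\hat F)\ge l(F^*)$, we have $c\sum x_i^2\le\sum x_i$. Expand $1/p_\delta(\cdot\,;F^*)$ to first order about $1/p_\delta$, and apply Lemmas~\ref{lem:gram} and~\ref{lem:rate}. The result is
\[
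c\|V-V^*\|^2\le\mathbb G(\hat F)-\mathbb G(F^*)-\sum_\delta\Big\langle\frac{e_\delta g_0V^*}{p_\delta},\ \sqrt n\hat D_\delta-e_\delta V^*\Big\rangle+o_1(N).
\]
This holds outside an event of probability $O(n^{-10})$. That event can be ignored in what follows, since all terms have $L_2$ norm $O(n)$.

An additive function has nonzero coefficients only on shapes with $s_1s_2=0$. Only $o(N)$ such $h$ have level at most $k+J$. By Lemma~\ref{lem:width} and Proposition~\ref{prop:wn}(a), the additive parts of the $\hat D_\delta$ therefore contribute $o_1(N)$, both to the score and to the inner products. The remaining part of the difference of scores is $\xi_n(\cI^{1/2}(V-V^*))$. By \eqref{eq:regular} and \eqref{eq:couple}, the variables $\zeta_h=(\xi_n-\xi)(\cI^{1/2}h)$ have $w_J\to0$. So $\xi_n$ may be replaced by $\xi$, and
\begin{equation}\label{eq:basic}
cE\|V-V^*\|^2\le E\big\{\xi(\cI^{1/2}V)-\xi(\cI^{1/2}V^*)-\ip{\cI V^*}{V-V^*}\big\}+o(N).
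\end{equation}

\emph{Local optimality.} On $Q$ we have $\partial_{12}(\cI_Q^{1/2}V)\ge-a_Q$. Apply Proposition~\ref{prop:wn}(d) on each square and add:
\begin{equation}\label{eq:local}
E\sum_Q\big\{\xi(\chi_Q\cI_Q^{1/2}V)-\xi(\chi_QU_Q)-\ip{\chi_Q\cI_Q^{1/2}U_Q}{V-\bar V}\big\}\le o(N).
\end{equation}
Compare the expectations of the three terms here with those in \eqref{eq:basic}, up to $o(N)$. The first differ by at most $C\eta^{1/12}N$, by \eqref{eq:smallweight}. The second differ by at most $C\eta N$, by Proposition~\ref{prop:wn}(c). The third differ by at most $C\eta^{1/2}N$, by \eqref{eq:VV}, stationarity and Cauchy--Schwarz. Hence $E\|V-\bar V\|^2\le C\eta^{1/12}N+o(N)$, which is \eqref{eq:approx} for the identity.

\emph{Projections.} Apply the contraction $\Pi_{k+J}$ to $V-\bar V$. The part of $\Pi_{k+J}$ formed by the $h$ whose supports have both sides at most $2^{-M}$ commutes with multiplication by $1_Q$. The rest has rank $o(N)$, so its contribution is $o(N)$ by Proposition~\ref{prop:wn}(a). This proves \eqref{eq:approx}. For the last assertion use Proposition~\ref{prop:wn}(b), and let first $J$ and then $M$ tend to infinity.
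\end{proof}

For $t\in Q$, the law of $U_Q(t)/v(a_Q)^{1/2}$ does not depend on $t$ and tends to $N(0,1)$. By regular variation, $v(a_Q)/v(a(t))$ is uniformly close to $1$ when $M$ and then $n$ are large. Thus Lemma~\ref{lem:approx} proves \eqref{eq:normal}.

\subsection{Tilted samples}

From now on $t$ is uniform on $S^\circ$ and independent of everything else, and $P$ and $E$ include this randomness. Fix $\tau\in\RR$; constants may depend on it. Put
\[
J_1=\lceil\tfrac34\log_2k\rceil,\qquad m_1=k+J_1,\qquad \beta_t=\beta_t^{m_1}.
\]
A \emph{tilt of order $j\le J_1$} is a family $\kappa=(\kappa_t)$ of functions on $S$ with $|\kappa_t|\le C\cK_t^{k+j}$. Put $\epsilon_t=\kappa_t/(n\sigma g_0)$ and $z_\delta=1\{\delta=11\}-p_{11}$. In the \emph{$\kappa$-sample}, $T\sim G_0$ and
\[
P(\Delta=\delta\mid T,t)=p_\delta(T)\{1+\epsilon_t(T)z_\delta(T)\}.
\]
The envelope $\bar\epsilon_t=\cK_t^{m_1}/(n\sigma)$ satisfies
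\begin{equation}\label{eq:env}
\sup\bar\epsilon_t\le n^{-1/3+o(1)},\qquad
\int\bar\epsilon_t(u)\,du+\int\bar\epsilon_t(u)\,dt\le n^{-2/3+o(1)},\qquad
n\|\bar\epsilon_t\|^2\le n^{o(1)} .
\end{equation}

We construct all these samples together, with the same $T_i$. Let $R_i$ be uniform on $[0,1]$, and let $\tilde\Delta_i$ be drawn from the three cells other than $11$ with probabilities proportional to $p_\delta(T_i)$. Put $\Delta_i^\kappa=11$ if $R_i\le P(\Delta=11\mid T_i,t)$, and $\Delta_i^\kappa=\tilde\Delta_i$ otherwise. The original sample is the case $\kappa=0$. We take $(1-\Pi_{m_0})\xi$ independent of all of these variables.

A superscript $\kappa$ marks a quantity computed from the $\kappa$-sample. Put $\Lambda^\kappa=l^\kappa(\hat F^\kappa)$ and $\Lambda=l(\hat F)$. Given $t$, the $\kappa$-sample has density
\[
\cL_t=\prod_i\{1+\epsilon_t(T_i)z_{\Delta_i}(T_i)\}
\]
with respect to the original one.

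\begin{lem}\label{lem:chaos}
Let $\kappa$ be a tilt of order $j$, and let $p$ be even. For each fixed $t$, $\|\cL_t\|_p\le\exp(C_p2^j)=n^{o(1)}$. If $R\subset S^\circ$ is a rectangle of area at least $2^{-k-j}$ and $|\omega|\le1$, then
\[
\Big\|\frac1{|R|}\int_R\omega(t)(\cL_t-1)\,dt\Big\|_p\le C_p(2^j/k)^{1/2}.
\]
\end{lem}

\begin{proof}
Fix points $t^1,\dots,t^p$, and put $\Gamma_{qr}=nE[(\epsilon_{t^q}\epsilon_{t^r}z_\Delta^2)(T)]$. By Lemma~\ref{lem:haar}(d),
\[
|\Gamma_{qr}|\le\frac{C2^j}k\min\Big\{k,\ 1+\log_+\frac{2^{-k-j}}{|t^q_1-t^r_1||t^q_2-t^r_2|}\Big\}.
\]
We have $E(z_\Delta\mid T)=0$. By \eqref{eq:env}, products of three or more factors $\epsilon$ have expectation at most $n^{-4/3+o(1)}$. Since $2^j\le2k^{3/4}$, it follows that for every set $B$ of indices,
\[
E\prod_{q\in B}\cL_{t^q}=\exp\Big(\sum_{q<r\text{ in }B}\Gamma_{qr}\Big)+O(n^{-1/4}).
\]
This gives the first claim. By inclusion and exclusion,
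\[
E\prod_{q=1}^p(\cL_{t^q}-1)=\sum_{\mathcal G}\prod_{qr\in\mathcal G}(e^{\Gamma_{qr}}-1)+O(n^{-1/4}),
\]
where $\mathcal G$ runs over the graphs on $\{1,\dots,p\}$ with no isolated vertex. Each has at least $p/2$ edges.

Now let the $t^q$ be independent and uniform on $R$. The $\log_+$ term then has an exponential moment bounded uniformly in $R$. Since $2^j/k\to0$, every fixed moment norm of $e^{\Gamma_{qr}}-1$ is $O(2^j/k)$. H\"older's inequality finishes the proof.
\end{proof}

The next lemma shows that the fine levels respond very little to a tilt, although the tilted and original laws need not be contiguous.

\begin{lem}\label{lem:fine}
Let $1\le j\le J_1$, and let $\kappa$ be a tilt of order $j$. Put
\[
Y_j=\sigma^{-1}\ip{\hat D^\kappa}{K_t^{k+j}-K_t^{k+j-1}},\qquad Y_+=\sigma^{-1}\ip{\hat D^\kappa}{\beta_t}.
\]
Then $|EY_j|\le C2^{-j/5}$, $|EY_+|\le Ck^{-1/4}$, and $\|Y_j\|_{3/2}+\|Y_+\|_{3/2}\le n^{o(1)}$.
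\end{lem}

\begin{proof}
Each $h$ of level $k+j$ has integral zero, and its support lies inside or outside $S^\circ$. Changing measure therefore gives
\[
EY_j=\frac1{|S^\circ|N}\,E\sum_{|h|=k+j}\sqrt n\hat D_h\,\zeta_h,\qquad
\zeta_h=\sqrt N\int_{S^\circ}h(t)(\cL_t-1)\,dt .
\]
By Lemma~\ref{lem:chaos}, $\|\zeta_h\|_8\le C\sqrt N\,2^{-(k+j)/2}(2^j/k)^{1/2}=C$. The first claim follows from \eqref{eq:level} and Lemma~\ref{lem:rate}.

For $Y_+$, regard $\kappa$ as a tilt of order $J_1$, and fix $0\le i\le m_1+1$. The map $t\mapsto B_i(t)$ is constant on $O(2^{m_1})$ rectangles $R$ that partition $S^\circ$ and have area between $2^{-m_1}$ and $2^{1-m_1}$. For $t\in R$ put
\[
x_R=\ip{\hat D}{\partial_{12}\phi_{B_i(t)}}=\int\phi_{B_i(t)}\,d(\hat F-F_0),\qquad
y_R=\frac1{|R|}\int_R(\cL_{t'}-1)\,dt' .
\]
The supports of these bump functions have bounded overlap. Hence $\sum_R|x_R|\le C$ and $\sum_Rx_R^2\le C2^{m_1}\|\hat D\|^2$. Lemma~\ref{lem:chaos} with $p=32$ gives $Ey_R^21\{|y_R|>1\}\le Ck^{-4}$. Splitting according to whether $|y_R|\le1$, we get
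\[
E\sum_R|R|\,|x_R|\,|1+y_R|\le C2^{-m_1}+C\sigma k^{-2}.
\]
Sum over $i$, and note that
\begin{equation}\label{eq:slack}
m_12^{-m_1}\le Ck^{-1/4}\sigma .
\end{equation}
This proves the second claim.

Finally, the kernel $\cK_t^{m_1}(u)$ has integral $O(k^2)$ in each variable. By Schur's test, the versions of $Y_j$ and $Y_+$ computed from the original sample have $L_2$ norm $O(k^2)$. H\"older's inequality and $\|\cL_t\|_4=n^{o(1)}$ give the last claim.
\end{proof}

We now show that tilting the sample amounts to adding a linear term to the log-likelihood. Let $F^\dagger$ be a measurable maximizer of $l(F)+\tau F(t)/\sigma$. For any $F$, write $\tilde F=(1-n^{-2})F+n^{-2}F_0$.

\begin{lem}\label{lem:transfer}
Let $\kappa,\kappa'$ be tilts. Let $F=\hat F^\kappa$, or else let $\kappa=0$ and $F=F^\dagger$. With probability at least $1-n^{-c}$,
\begin{equation}\label{eq:transfer}
l^{\kappa'}(\tilde F)\ge l^\kappa(F)+\sigma^{-1}\ip{\kappa_t'-\kappa_t}{F-F_0}-n^{-c}.
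\end{equation}
In particular, with probability at least $1-2n^{-c}$,
\begin{equation}\label{eq:sandwich}
\sigma^{-1}\ip{\kappa_t'-\kappa_t}{\hat D^\kappa}-n^{-c}\le\Lambda^{\kappa'}-\Lambda^\kappa\le\sigma^{-1}\ip{\kappa_t'-\kappa_t}{\hat D^{\kappa'}}+n^{-c}.
\end{equation}
\end{lem}

\begin{proof}
Put $\cQ(F)=\sum_i\bar\epsilon_t(T_i)\sum_\delta D_\delta(T_i)^2$. We first show that, with probability at least $1-n^{-c}$,
\begin{equation}\label{eq:good}
\|D\|_*\le n^{-3/10}\qquad\text{and}\qquad\cQ(F)\le n^{-1/10}.
\end{equation}
By \eqref{eq:env} and Lemmas~\ref{lem:gram} and~\ref{lem:rate}, $E\cQ(\hat F)\le n^{-1/3+o(1)}$. Markov's inequality therefore gives $\|\hat D\|_*\le\frac12n^{-3/10}$ and $\cQ(\hat F)\le n^{-1/5}$, outside an event of probability $n^{-c}$. Since $\|\cL_t\|_2=n^{o(1)}$, the same is true of $\hat F^\kappa$, with a smaller $c$.

For $F^\dagger$, put $y=\|F^\dagger-\hat F\|_*$. We have $l(\hat F)\ge l((\hat F+F^\dagger)/2)$, and $(\log)''\le-1$ on $(0,1]$. With Lemma~\ref{lem:gram}, this gives
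\[
cny^2-Cn^{1/5}\le l(\hat F)-l(F^\dagger)\le|\tau|\,|F^\dagger(t)-\hat F(t)|/\sigma .
\]
Every distribution function satisfies $|D(t)|\le C\|D\|^{1/2}$ on $S^\circ$. Indeed, $F$ is monotone and $F_0$ is Lipschitz, so $|D|\ge|D(t)|/2$ on a square of side $c|D(t)|$. The right side above is therefore at most $Cn^{1/3}(y^{1/2}+n^{-3/20})$, and $y\le Cn^{-2/5}$. By Lemma~\ref{lem:gram} and \eqref{eq:env}, $\cQ(F^\dagger)\le2\cQ(\hat F)+n^{-2/15+o(1)}$. This proves \eqref{eq:good}.

Next, $l^\kappa(\tilde F)\ge l^\kappa(F)-2/n$, and
\[
\log\frac{p_\delta(u;\tilde F)}{p_\delta(u)}=\frac{D_\delta(u)}{p_\delta(u)}+O\big(D_\delta(u)^2\log n+n^{-2}\big).
\]
Condition on $t$ and the $\kappa$-sample. This fixes $F$. The $\Delta_i^{\kappa'}$ are then independent, and $\Delta_i^{\kappa'}\ne\Delta_i^\kappa$ has probability at most $C\bar\epsilon_t(T_i)$. In $l^{\kappa'}(\tilde F)-l^\kappa(\tilde F)$, the remainder terms have conditional absolute mean $O(\cQ(F)\log n+1/n)$, and the linear terms have conditional variance $O(\cQ(F))$. On \eqref{eq:good} both are polynomially small.

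The conditional mean of the linear terms is $\sum_\delta\sum_i\omega_\delta(X_i^\kappa)D_\delta(T_i)$, where
\[
\omega_\delta(X^\kappa)=\frac{P(\Delta^{\kappa'}=\delta\mid X^\kappa,t)-1\{\Delta^\kappa=\delta\}}{p_\delta(T)} .
\]
Here $|\omega_\delta|\le C\bar\epsilon_t(T)$ and $E(\omega_\delta\mid T,t)=(\epsilon'_t-\epsilon_t)z_\delta$. Since $\sum_\delta z_\delta D_\delta=D$, the population version of this sum is exactly $\sigma^{-1}\ip{\kappa_t'-\kappa_t}D$.

It remains to bound the centered sums
\[
\zeta(W)=\sum_i\{\omega_\delta(X_i^\kappa)W(T_i)-E[\omega_\delta(X_i^\kappa)W(T_i)\mid t]\},
\]
uniformly over $\|W\|_\cV\le8$ and $\|W\|\le n^{-3/10}$. We bound the expected supremum in three ranges of levels, using \eqref{eq:env}.
\begin{itemize}
\item For $2^{|h|}\le\sqrt n$ we have $\sum E\zeta(h)^2\le n^{1/2+o(1)}$. By Cauchy--Schwarz these levels contribute at most $n^{-1/20+o(1)}$.
\item For $\sqrt n<2^{|h|}\le n$, Rosenthal's inequality gives $E\max|\zeta(h)|\le n^{1/6+1/100+o(1)}$, while $\sum|W_h|\le n^{-1/4+o(1)}$ by Lemma~\ref{lem:haar}(a).
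\item By Lemma~\ref{lem:haar}(b), the higher levels contribute at most $n^{-1/3+o(1)}$.
\end{itemize}
Markov's inequality now proves \eqref{eq:transfer}. Applying it in both directions gives \eqref{eq:sandwich}.
\end{proof}

Put
\[
\hat x=\hat D(t)/\sigma,\qquad \varsigma=s_n(t)/\sigma .
\]
Then $\hat x$ is tight and $c\le\varsigma\le C$. For variables depending on $n$ and $J$, write $o_*(1)$ if $\lim_{J\to\infty}\limsup_nP(|\cdot|>\varepsilon)=0$ for every $\varepsilon>0$.

\begin{lem}\label{lem:response}
Let $\kappa_t=\tau K_t^{k+J}$. Both $\hat D^\kappa(t)/\sigma$ and $\Pi_{k+J}\hat D^\kappa(t)/\sigma$ equal $\hat x+2\tau\varsigma^2+o_*(1)$. Moreover,
\[
\Lambda^\kappa-\Lambda=\tau\hat x+\tau^2\varsigma^2+o_*(1).
\]
\end{lem}

\begin{proof}
Fix $J\le J'$ and $M$. Write $\Pi'=\Pi_{k+J'}$, and let $Q$ be the square containing $t$. By \eqref{eq:couple} and Proposition~\ref{prop:wn}(a), we may replace $U_Q$ by $U_{a_Q}(\xi^*)$ in \eqref{eq:approx}. The statement then involves only the sample and the independent noise $(1-\Pi_{m_0})\xi$. As $\|\cL_t\|_2\le C_J$, it carries over to the $\kappa$-sample:
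\begin{equation}\label{eq:carry}
\limsup_nN^{-1/2}E\big|\sqrt n\,\Pi'\hat D^\kappa(t)-\cI_Q^{-1/2}\Pi'U_{a_Q}(\xi^{*\kappa})(t)\big|\le C_J\,\varepsilon_M^{1/2}.
\end{equation}

Since $\sum_\delta e_\delta z_\delta=1$, the mean of $\xi_n^\kappa-\xi_n$ given $t$ is the function $\tau K_t^{k+J}/(N\cI)^{1/2}$. Replacing $\cI$ by the constant $\cI(t)$ changes it by $o(1)$ in norm, because all but $o(k)$ of the shapes in $K_t^{k+J}$ have supports shrinking to $t$. The total variance of $\Pi_{m_0}(\xi_n^\kappa-\xi_n)$ is at most $Cm_02^{m_0}\int\bar\epsilon_t(u)\,du\to0$. Thus
\[
\big\|\xi^{*\kappa}-\xi-\tau K_t^{k+J}/(N\cI(t))^{1/2}\big\|=o_p(1).
\]
Parts (a) and (g) of Proposition~\ref{prop:wn} now give
\[
\frac{\Pi'U_{a_Q}(\xi^{*\kappa})(t)-\Pi'U_Q(t)}{(N\cI_Q)^{1/2}}=\frac{\tau\rho_J(a_Q)}{N(\cI_Q\,\cI(t))^{1/2}}+o_p(1).
\]
By parts (b) and (e), the right side differs from $2\tau\varsigma^2$ by at most $C2^{-J/5}+o_p(1)$, plus a term that vanishes as $M\to\infty$. Combine this with \eqref{eq:approx} and \eqref{eq:carry}, and let $M\to\infty$:
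\[
\big|\Pi'\hat D^\kappa(t)/\sigma-\Pi'\hat D(t)/\sigma-2\tau\varsigma^2\big|\le C2^{-J/5}+o_p(1),
\]
with $C$ independent of $J$ and $J'$.

Take $J'=J$ and use the last assertion of Lemma~\ref{lem:approx}. This gives the claim for $\Pi_{k+J}\hat D^\kappa(t)$. That assertion also shows, since $\|\cL_t\|_2\le C_J$, that $(\hat D^\kappa-\Pi'\hat D^\kappa)(t)/\sigma$ is arbitrarily small in probability when $J'$ is large relative to $J$. This gives the claim for $\hat D^\kappa(t)$.

Finally, divide the interval between $0$ and $\tau$ into finitely many equal parts and apply \eqref{eq:sandwich} to each. Up to $o_*(1)$, the difference $\Lambda^\kappa-\Lambda$ lies between two Riemann sums for $\int_0^\tau(\hat x+2u\varsigma^2)\,du$. Let the mesh tend to zero.
\end{proof}

\subsection{Proofs of the theorems}

\begin{proof}[Proof of Theorem~\ref{thm:parabola}]
We have already proved \eqref{eq:normal}. Define
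\[
H(\tau)=\max_F\{l(F)+\tau D(t)/\sigma\}-\Lambda .
\]
We claim that for each $\tau$,
\begin{equation}\label{eq:H}
H(\tau)=\tau\hat x+\tau^2\varsigma^2+o_p(1).
\end{equation}
Fix $J$. Let a superscript $j$ refer to the tilt $\tau K_t^{k+j}$, for $J\le j\le J_1$, and a superscript $+$ to the tilt $\kappa_t^+=\tau K_t^{m_1}+|\tau|\beta_t$. Put
\[
R_J=\tau\{\hat D^J(t)-\Pi_{k+J}\hat D^J(t)\}/\sigma,\qquad B=H(\tau)-(\Lambda^J-\Lambda)-R_J .
\]
By Lemma~\ref{lem:response}, it suffices to prove that $B=o_*(1)$. Let $\mathcal E$ be the event on which all of the $O(\log k)$ applications of Lemma~\ref{lem:transfer} below are valid. Then $P(\mathcal E^c)\le n^{-c}$ for some $c>0$.

For a lower bound, use \eqref{eq:transfer} with $F=\hat F^J$ and $\kappa'=0$, and insert $\tilde F$ in the definition of $H$. This gives $B\ge-2n^{-c}$ on $\mathcal E$.

For an upper bound, use Lemma~\ref{lem:haar}(c), \eqref{eq:slack}, and \eqref{eq:transfer} with $F=F^\dagger$. On $\mathcal E$,
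\[
H(\tau)+\Lambda\le l(F^\dagger)+\sigma^{-1}\ip{\kappa_t^+}{F^\dagger-F_0}+Ck^{-1/4}\le\Lambda^++Ck^{-1/4}.
\]
Pass from $\Lambda^+$ down to $\Lambda^J$ one tilt at a time, using the upper bound in \eqref{eq:sandwich}. Bound $-R_J$ by expanding up to level $m_1$ and applying Lemma~\ref{lem:haar}(c) again. We obtain $B\le Y+Ck^{-1/4}$ on $\mathcal E$, where
\[
Y=\frac\tau\sigma\sum_{j=J+1}^{J_1}\ip{\hat D^j-\hat D^J}{K_t^{k+j}-K_t^{k+j-1}}+\frac{|\tau|}\sigma\ip{\hat D^++\hat D^J}{\beta_t}.
\]
By Lemma~\ref{lem:fine}, $|EY|\le C2^{-J/5}+Ck^{-1/4}$ and $\|Y\|_{3/2}\le n^{o(1)}$. Hence
\[
E[(B+2n^{-c})1_{\mathcal E}]\le|EY|+\|Y\|_{3/2}P(\mathcal E^c)^{1/3}+o(1)\le C2^{-J/5}+o(1).
\]
The variable on the left is nonnegative, so $B=o_*(1)$ by Markov's inequality. This proves \eqref{eq:H}.

The function $H$ is convex, so \eqref{eq:H} holds uniformly for $\tau$ in compact sets \cite{Pollard}. The profile
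\[
\pi(x)=\max\{l(F):D(t)=\sigma x\}-\Lambda
\]
is concave and upper semicontinuous, and $H(\tau)=\max_x\{\pi(x)+\tau x\}$. By convex duality, and since $\hat x$ is tight and $c\le\varsigma\le C$,
\[
\pi(x)=\inf_\tau\{H(\tau)-\tau x\}=-\frac{(\hat x-x)^2}{4\varsigma^2}+o_p(1),
\]
uniformly for bounded $x$. Now $2\log\lambda_n(t,F_0(t)+xs_n(t))=-2\pi(\varsigma x)$ and $\hat x=\varsigma Z_n(t)$. This is \eqref{eq:parab}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $x=0$ in \eqref{eq:parab}. Then use \eqref{eq:normal} and the uniform continuity of the distribution function of $\frac12\chi_1^2$.
\end{proof}

\section{Related models and further problems}\label{sec:further}

Nothing in this section is claimed as proved.

\subsection{Prescribed points and the boundary}

We expect Theorem~\ref{thm:main} to hold at every interior point when the densities are smooth. We also expect it to hold under the support conditions of \cite{GW}, where the $p_\delta$ vanish on parts of the boundary. The first extension seems to need a pointwise bound on the bias of the MLE, which an $L_2$ argument such as Lemma~\ref{lem:approx} does not give. The second needs a sharp bound on the contribution of a boundary strip to the log-likelihood. Since the averaging in our proof is over only about $\log n$ shapes, the convergence may be slow, and a numerical study would be useful.

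\subsection{Current status data in $\RR^d$}

The scaling argument behind Proposition~\ref{prop:wn}(e) suggests the index $2/3$ in every dimension. We therefore conjecture that $\frac12\chi_1^2$ is the limit for all $d\ge2$. The sharp entropy estimates of \cite{BNU} should help with the analogue of Proposition~\ref{prop:wn}(b). The main obstacle lies elsewhere. Our proof uses a level with $k^{1/2}\ll2^{J_1}\ll k$, where the first inequality is needed in \eqref{eq:slack} and the second in Lemma~\ref{lem:chaos}. For $d\ge3$ the corresponding requirements are incompatible.

\subsection{Other models}

The constraint $\partial_{12}F\ge0$ also governs the in-out and case 2 censoring models discussed in \cite{GW}, entirely monotone regression \cite{FGS}, and scale mixtures of uniform densities \cite{KKG}. Proposition~\ref{prop:wn} does not refer to a sampling scheme, so it should apply to these models as well. We expect the same limit whenever the Fisher information is locally a constant multiple of the $L_2$ inner product.

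\section{Appendix}\label{sec:app}

Here we prove Proposition~\ref{prop:wn}. Parts (f) and (g) rest on the following fact: as a function of $t$, the quadratic form of a bounded matrix in $K_t^m$ is close to its diagonal part.

\begin{lem}\label{lem:offdiag}
Let $(\Theta_{hh'})_{|h|,|h'|\le m}$ be a matrix of operator norm at most $1$. For shapes $s\ne s'$, put $g_{ss'}=\sum\Theta_{hh'}hh'$, the sum being over $h$ of shape $s$ and $h'$ of shape $s'$. The sum of the $g_{ss'}$ over any set of such pairs has norm at most $C\sqrt m\,2^m$.
\end{lem}

\begin{proof}
The products $hh'$ in $g_{ss'}$ have disjoint supports. Put $u=s_1-s_1'$. We have
\[
\|hh'\|^2\le C2^{(|s|+|s'|-|u|)/2},\qquad \sum\Theta_{hh'}^2\le C2^{\min(|s|,|s'|)}.
\]
Hence $\|g_{ss'}\|\le C2^{(|s|+|s'|)/2-|u|/4}$.

If $s_j\ne s_j'$, then as a function of the $j$th variable $g_{ss'}$ lies in the range of $P_i-P_{i-1}$, with $i=\max(s_j,s_j')$. So the functions $g_{ss'}$ with given $|s|$, $|s'|$ and $u$ are orthogonal. There are at most $m+1$ of them. Sum over $|s|$, $|s'|$ and $u$ by the triangle inequality.
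\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:wn}]
(a) The set $\cC_a$ is convex and compact in $L_2$, and it contains $0$. Its elements are $Ca$-Lipschitz and have $\cV$-norm at most $Ca$, so $\xi$ is continuous on it. Thus $U$ exists, is unique, and is characterized by
\begin{equation}\label{eq:VI}
\ip{\xi-U}{W-U}\le0\qquad\text{for all }W\in\cC_a .
\end{equation}
Adding these inequalities for $\xi$ and $\xi+f$ gives the Lipschitz property. Stationarity follows from the translation invariance of $\cC_a$. So $EU(t)$ is constant, and it is zero because $\int U=0$. The last claim is the Gaussian concentration inequality \cite{Ledoux}.

\medskip
(b) Let $|h|=k+j$ with $j\ge0$. The coefficients of one shape have a common law, so Lemma~\ref{lem:haar}(a) gives $E|U_h|\le C2^{-3j/2}$. For $Z=U_h$ or $Z=\xi(h)$,
\[
E|U_hZ|\le(E|U_h|)^{5/6}(E|U_h||Z|^6)^{1/6}\le C2^{-5j/4}.
\]
Summing over $h$ proves the tail bounds. Since $EU_h^2\le1$ for every $h$, it also proves $v(a)\le CN$. So $U$ is admissible.

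For the lower bound, consider the $h$ of shapes $(i,k-i)$, $1\le i<k$, and put $\bar h=h/\sup|h|$. Let $h^-$ be the basis function whose support is the lower left quarter of the support of $h$. The signs $\varepsilon_h={\rm sign}\,\xi(h^-)$ are independent. Let $\mu$ have density
\[
\prod_{i=1}^{k-1}\Big(1+\sum_{h\text{ of shape }(i,k-i)}\varepsilon_h\bar h\Big).
\]
Expand the product. Each nonzero term other than $1$ is a product of distinct signs times $\pm\bar h'$, for a basis function $h'$ of shape $(\max i,\,k-\min i)$. Hence $\mu\in\mathcal M$.

The function $A\bar h'$ is the tent $\int_{[0,t]}\bar h'$ projected on the functions with zero marginals. So $\|A\bar h'\|^2\le C2^{-3|h'|}$, and $\ip{A\bar h}{h^-}\ge c2^{-3k/2}$. Only the terms with a single sign are correlated with $\xi$, and therefore $E\xi(aA\mu)\ge cN$. Distinct products of signs are orthonormal, and at most $Ck2^{k+u}2^u$ terms have $\max i-\min i=u$. Therefore
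\[
E\|aA\mu\|^2\le Ca^2\sum_{u\ge0}k2^{k+2u}2^{-3(k+u)}\le CN .
\]
A small constant multiple of $aA\mu$ lies in $\cC_a$. It shows that
\[
\Phi(a):=E\{\xi(U)-\tfrac12\|U\|^2\}\ge cN .
\]
Now $\Phi(a)\le E\xi(U)$, so \eqref{eq:width} with a large fixed $J$ forces $E\|U\|^2\ge cN$.

For the supremum, write $U=aA\mu$, now with the optimal $\mu$. Apply \eqref{eq:decomp} with $m=k$ at a point $t\in S^\circ$. The first and last terms are at most $Ca2^{-k}$, because $U$ is Lipschitz. The other terms annihilate additive functions. As in Lemma~\ref{lem:haar}, the $i$th is at most
\[
a(\mu+\lambda)(B_i(t))\le\ip U{\partial_{12}\phi_{B_i(t)}}+Ca2^{-k}.
\]
Thus $|U(t)|\le|\ip U{K^k_t}|+|\ip Uf|+Ck2^{k/2}$ for a deterministic $f$ with $|f|\le C\cK_t^k$. Both test functions have norm $O(\sqrt N)$. By (a), $|U(t)|\le Ck2^{k/2}$ except with probability $n^{-12}$. Stationarity extends this to every $t$. A union bound over a grid of mesh $n^{-1/2}$ and the Lipschitz property finish the proof of (b).

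\medskip
(c) The first claims follow from (a), (b), \eqref{eq:regular} and Lemma~\ref{lem:width}. The map $\omega\mapsto E\xi(\omega U)$ is a bounded, translation invariant linear functional on the continuous periodic functions. It is therefore a multiple of the integral.

\medskip
(d) Let $\gamma(y)=\ip{U-\xi}{A\delta_y}$. By \eqref{eq:VI}, $\mu$ minimizes $\int\gamma\,d\mu$ over $\mathcal M$. This is an optimal transport problem with a continuous cost. By Kantorovich duality \cite[Theorem 5.10]{Villani}, there is a function
\[
\Psi(y)=\gamma(y)-\psi_1(y_1)-\psi_2(y_2)\ge0\qquad\text{with}\qquad\int\Psi\,d\mu=0,
\]
where $\psi_1=\min_{y_2}(\gamma-\psi_2)$ and $\psi_2=\min_{y_1}(\gamma-\psi_1)$. Hence the modulus of continuity of $\Psi$ is at most three times that of $\gamma$, and $\min\Psi=0$.

By (a), the increments of $\gamma$ are sub-Gaussian with variance parameter $C|y-y'|$. By Dudley's bound, the modulus of $\gamma$ at scale $\ell$ has second moment $O(\ell\log(1/\ell))$, and its oscillation has second moment $O(1)$. So $\sup(|\sM\Psi|+|\nabla\sM\Psi|)$ is bounded by a random variable with second moment $O(k/\ell)=o(N)$.

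Differentiating $\gamma$ shows that $\partial_{12}\sM\Psi$ equals $\sM(U-\xi)$, up to the smoothed marginal averages of $\xi$. These have expected squared norm $O(1/\ell)=o(N)$. Therefore
\[
\partial_{12}(\chi\,\sM\Psi)=\chi\,\sM(U-\xi)+e,\qquad\|e\|^2\le o_1(N).
\]
The test function $\chi\,\sM\Psi$ is nonnegative, and $\partial_{12}(W-U)\ge-a\mu$ near its support. Hence
\[
\ip{W-U}{\partial_{12}(\chi\,\sM\Psi)}\ge-a\int\chi\,\sM\Psi\,d\mu\ge-a\int(\sM\Psi-\Psi)\,d\mu=-\ip{U-\xi}{(\sM-1)U}.
\]
In the last step the $\psi_j$ drop out, because $\mu$ has uniform marginals. The right side is $o_1(N)$ by (c). It follows that $\ip{\xi-U}{\sM(\chi(W-U))}\le o_1(N)$, and (c) allows us to remove $\sM$.

\medskip
(e) Let $q>0$. Let $U'$ and $v'$ belong to the same problem on the torus of side $qL$. The map $W\mapsto qW(q\,\cdot)$ is an isometry between the two $L_2$ spaces, and it multiplies mixed derivatives by $q^3$. Thus
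\begin{equation}\label{eq:scale}
q^2v'(a)=v(q^3a),
\end{equation}
and parts (a) to (d) hold for $U'$.

Fix $1\le q\le2$, and drive both problems by one white noise on $[0,qL]^2$. Take a nonzero $\chi$ as in (d). Apply (d) to $U$ with $W=U'$, and to $U'$ with $W$ the periodic extension of $U$. When the two inequalities are added, the noise cancels, and we get
\[
E\int\chi(U-U')^2=o(N).
\]
By stationarity and (b), $v'(a)/v(a)\to1$. Together with \eqref{eq:scale}, this gives $v(q^3a)/v(a)\to q^2$ as $a\to\infty$. So $v$ is regularly varying with index $2/3$.

Next,
\[
\Phi(a)/a=E\max_{W\in\cC_1}\{\xi(W)-\tfrac a2\|W\|^2\}.
\]
This function of $a$ is convex, has derivative $-L^2v(a)/(2a^2)$, and tends to zero at infinity. By Karamata's theorem \cite[Section 1.5]{BGT},
\[
\Phi(a)=\frac{L^2a}2\int_a^\infty\frac{v(x)}{x^2}\,dx\sim\frac32L^2v(a).
\]
Hence $L^2\rho(a)=\Phi(a)+\frac12L^2v(a)\sim2L^2v(a)$.

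\medskip
(f) Let $t$ be uniform on $S$ and independent of $\xi$. Then $U(t)$ has the law of $U(0)$. Fix a large $J$, and write $\Pi_{k+J}U(t)=\sum_{i\ge0}M_i$, where $M_i$ collects the $h$ with $s_1=i$. For $i\ge1$, the $M_i$ are martingale differences for the $\sigma$-fields generated by $\xi$, $t_2$ and $I_i(t_1)$, and $M_i^2$ is predictable.

For fixed $t$ we have $M_i=\ip U{f_i}$, where the $f_i$ are orthogonal and $\|f_i\|^2\le C_J2^k$. By (a), $EM_0^2=o(N)$ and $\sum EM_i^4=o(N^2)$. Moreover, $(\sum M_i^2)^{1/2}$ is a $C_J2^{k/2}$-Lipschitz function of $\xi$, so its variance given $t$ is $o(N)$.

The covariance matrix of the $U_h$ has norm at most $1$, and its diagonal entries depend only on the shape. Lemma~\ref{lem:offdiag} therefore gives
\[
E\Big(\sum M_i^2\,\Big|\,t\Big)=v_J+o_p(N),\qquad v_J=L^{-2}E\|\Pi_{k+J}U\|^2 .
\]
So $\sum M_i^2=v_J+o_p(N)$. The martingale central limit theorem \cite[Corollary 3.1]{HH} shows that $\Pi_{k+J}U(t)/\sqrt{v_J}\to_dN(0,1)$. Let $J\to\infty$ and use (b).

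\medskip
(g) Write $K=K_t^{k+J}$ and $K'=K_t^{k+J'}$. Both have norm $O(\sqrt N)$. Fix $0<\vartheta<1$. Let $\xi'$ be an independent copy of $\xi$, and let $E'$ integrate over $\xi'$. Put
\[
\xi_\vartheta=\vartheta\xi+(1-\vartheta^2)^{1/2}\xi',\qquad\bar U(\xi)=E'U_a(\xi_\vartheta).
\]
The map $\bar U$ is $1$-Lipschitz, and it is smooth along finite-dimensional subspaces. Its Jacobian has norm at most $1$ and entries
\[
\Theta_{hh'}=\partial_{h'}\bar U_h=\vartheta(1-\vartheta^2)^{-1/2}E'[\ip{U_a(\xi_\vartheta)}h\,\xi'(h')].
\]
The derivative of $\ip{\bar U}{K'}$ in the direction $K$ is $\sum\Theta_{hh'}h(t)h'(t)$, summed over $|h|\le k+J'$ and $|h'|\le k+J$. By Lemma~\ref{lem:offdiag}, the terms with $h\ne h'$ contribute $o(N)$ in mean square. The diagonal part is
\[
\vartheta(1-\vartheta^2)^{-1/2}E'\Big\langle U_a(\xi_\vartheta),\sum_{|h|\le k+J}h(t)^2\xi'(h)h\Big\rangle .
\]
For each $t$ its mean is $\vartheta\rho_J(a)$, because $E\Theta_{hh}=\vartheta E[U_h\xi(h)]$ depends only on the shape of $h$. As a function of $\xi$ it is Lipschitz, with constant at most
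\[
C_\vartheta\Big(\sum_{|h|\le k+J}h(t)^4\Big)^{1/2}=O(\sqrt k\,2^k)=o(N).
\]
Hence the directional derivative equals $\vartheta\rho_J(a)+o(N)$ in mean square.

For bounded $u$, the law of $\xi+uK/\sqrt N$ has a Cameron--Martin density bounded in $L_2$. So the same estimate holds in mean at these shifted points, uniformly in $u$. Integrating from $u=0$ to $u=\tau$ gives
\[
\ip{\bar U(\xi+\tau K/\sqrt N)-\bar U(\xi)}{K'}=\vartheta\tau\rho_J(a)/\sqrt N+o_p(\sqrt N).
\]
Finally, a $\|K'\|$-Lipschitz function of $\xi$ has gradient bounded by $\|K'\|$, so its Hermite expansion gives
\[
E\ip{\bar U-U}{K'}^2\le2(1-\vartheta)E\|K'\|^2\le C(1-\vartheta)N .
\]
By Cauchy--Schwarz, the corresponding absolute mean at the shifted point is at most $C\{(1-\vartheta)N\}^{1/2}$. Letting $\vartheta\to1$ proves (g).
\end{proof}

\end{document}
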